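\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}

\title{The mixing time of the square ice Glauber dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
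We study the single-site Glauber dynamics for square ice, or equivalently for proper three-colorings of a finite portion of $\Z^2$, seen as a $(2+1)$-dimensional interface. This chain has long been known to mix in polynomial time. The mean-curvature heuristics predicts a mixing time $L^{2+o(1)}$ in a domain of diameter $L$.

We prove this prediction for flat boundary conditions and, more generally, for planar boundary conditions of any non-extremal slope: $T_{mix}\le L^2(\log L)^C$ in domains of arbitrary shape, and $T_{mix}\ge cL^2$ if the domain contains a macroscopic square. We use the barrier induction developed for lozenge tilings by Caputo, Martinelli and Toninelli and by Laslier and Toninelli. It requires sharp fluctuation bounds for tilted surfaces, which were not available for square ice. We show that the variance of height differences is at most logarithmic at every non-extremal slope. This comes from a Bochner-type inequality for the tower dynamics of Luby, Randall and Sinclair, and uses neither integrability nor crossing estimates.
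\end{abstract}

\maketitle

\section{Introduction}

A \emph{height function} on $\Z^2$ is an integer-valued function that changes by exactly one along every edge. Fix a finite set $\Lambda\subset\Z^2$ and prescribe the heights outside of it. The uniform measure on the resulting height functions is called \emph{square ice}; it is the six-vertex model with all weights equal. Read modulo $3$, it describes uniform proper three-colorings of $\Lambda$ (see Remark \ref{rem:col}).

In the Glauber dynamics, each site of $\Lambda$ resamples its height at rate one, given the heights of its neighbors. Only local extrema can move, and they move by $\pm2$. Luby, Randall and Sinclair \cite{LRS} proved that a non-local variant, in which whole segments of sites move together, mixes in polynomial time. The comparison method of \cite{RT} transfers polynomial bounds to the single-site chain, and free boundary conditions were treated in \cite{GMP}. These arguments give $T_{mix}\le L^C$ in a domain of diameter $L$, with $C$ well above $2$. We prove here that $T_{mix}$ is $L^2$ up to logarithmic factors when the boundary height is planar. To our knowledge this was open even for a square with flat boundary condition.

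The exponent $2$ is expected because a reversible interface should relax by an anisotropic form of mean curvature flow \cite{Spohn,Henley}. This picture has been made rigorous for dimer models. After Wilson's analysis of a non-local chain \cite{Wilson}, the bound $L^{2+o(1)}$ for single flips was obtained for lozenge tilings with planar boundary height in \cite{CMT}, and for domino tilings with planar boundary height in \cite{LT15}. For lozenges it was extended to curved limit shapes without facets by Laslier and Toninelli \cite{LT}, and to the hexagon by Aggarwal and Toninelli \cite{AT}.

We take our strategy from \cite{LT}, where it is traced back to \cite{CMT}. The evolving surface is kept below a strictly concave barrier. Monotonicity allows one to run the dynamics only in a mesoscopic disk, just large enough for the curvature of the barrier to beat the equilibrium fluctuations. Once the disk has equilibrated, the barrier can be lowered. The scheme gives the exponent $2$ only if the fluctuations in a disk of radius $r$ are known to be $r^{o(1)}$. Moreover this is needed \emph{for every tangent plane of the barrier}, so tilted surfaces enter even if the boundary condition is flat.

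For dimers such estimates come from the determinantal structure, which square ice lacks. At zero slope its height function delocalizes \cite{CPST}, with logarithmic variance \cite{DHLRR,DKMO}. The proofs rest on symmetries and crossing estimates specific to that slope. At non-zero slope we know of no earlier bound better than the fluctuations of order $\sqrt r$ given by the martingale method of \cite{CEP}. Our second result is a logarithmic upper bound on the variance at every non-extremal slope. Its proof is dynamical: we turn the volume estimate of \cite{LRS} into a Bochner-type inequality, which compares the covariance of the heights with the Green function of a two-dimensional electrical network.

\subsection{The broader context}

For continuous heights with a uniformly convex interaction, the comparison of covariances with Green functions is the Helffer--Sj\"ostrand representation \cite{HS,NS}. Bochner-type identities for Markov chains were developed in \cite{BCDP}, and for cell complexes in \cite{Forman}. Proposition \ref{prop:bochner} is in this spirit. The new point is that the rates of \cite{LRS} give all the terms of the identity the right sign.

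Equal weights matter: in the ordered phases of the six-vertex model the Glauber dynamics can be exponentially slow \cite{FR}. More generally, interfaces without determinantal structure have been hard to treat. For the low-temperature planar Ising model with plus boundary condition, a polynomial mixing bound was obtained only recently \cite{GG}.

We do not treat curved limit shapes, free boundary conditions, or domains with macroscopic frozen regions such as alternating sign matrices.

\subsection*{Organization of the article}
Section \ref{sec:results} contains the definitions and the two theorems. Section \ref{sec:prel} states the tools and outlines the argument. In Section \ref{sec:UB} we derive the mixing time bounds from an inductive statement, which is proved in Section \ref{sec:core}. Section \ref{sec:tower} is devoted to the tower dynamics, and Section \ref{sec:var} to the variance bound.

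\section{Statement of the problem and results}\label{sec:results}

\subsection{Preliminary definitions}

We write $x\sim y$ for nearest neighbors in $\Z^2$, $e_1,e_2$ for the basis vectors, and $\partial\Lambda$ for the set of sites outside $\Lambda$ with a neighbor in $\Lambda$. Height functions $h:\Z^2\to\Z$ are normalized by $h(x)\equiv x_1+x_2\pmod 2$. For $a\in(0,1)$, let
\[
\mathbb S_a=[-1+a,1-a]^2 .
\]
A \emph{plane} is an affine function $Q$ with slope in $[-1,1]^2$. We let $\lfloor Q\rfloor(x)$ be the largest integer not exceeding $Q(x)$ with the parity of $x_1+x_2$. This defines a height function.

\begin{definition}
A \emph{system} is a set $\Omega=\{h:h^-\le h\le h^+\}$ of height functions, where $h^-\le h^+$ are height functions that differ at finitely many sites. Its uniform measure is denoted $\pi_\Omega$.
\end{definition}

Maxima and minima of height functions are height functions. Hence any finite non-empty set of height functions defined by pointwise bounds is a system. The main example is the set $\Omega_{\Lambda,g}$ of height functions that agree with a height function $g$ outside a finite set $\Lambda$. Its uniform measure is $\pi_{\Lambda,g}$.

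We also need periodic surfaces. Let $n$ be even and let $s\in\mathbb S_a$ satisfy $ns\in(2\Z)^2$. Let $\mathcal H_{n,s}$ be the set of height functions with $h(x+ne_i)=h(x)+ns_i$ for $i=1,2$, and let $\mu_{n,s}$ be the uniform measure on those with $h(0)=0$. The law of the increments under $\mu_{n,s}$ is translation invariant, so $h(z)$ has mean $s\cdot z$. When $an>2$, an order interval of $\mathcal H_{n,s}$ is called a \emph{periodic system}, and its sites are understood modulo $n$.

\subsection{The dynamics and its stationary measure}

In the Glauber dynamics $(h_t)_{t\ge0}$ of a system $\Omega$, each site $x$ has an independent Poisson clock of rate one. When it rings, a fair coin proposes to add $2$ to $h(x)$ or to subtract $2$ from it. This \emph{flip} is performed if the result belongs to $\Omega$. The chain is irreducible and reversible with respect to $\pi_\Omega$. Its mixing time $T_{mix}$ is the first time at which, from every initial condition, the law of $h_t$ is within total variation distance $1/4$ of $\pi_\Omega$.

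\begin{remark}[Three-colorings]\label{rem:col}
If $\Z^2\setminus\Lambda$ is connected, then $h\mapsto h\bmod 3$ is a bijection from $\Omega_{\Lambda,g}$ to the proper three-colorings that agree with $g\bmod3$ outside $\Lambda$. It maps our chain to the usual heat-bath dynamics on colorings. The flat boundary condition, a checkerboard in two colors, has slope zero.
\end{remark}

\subsection{The mixing time bounds}

\begin{assumption}[The domain and the boundary condition]\label{ass}
We are given $a\in(0,1)$, a slope $s\in\mathbb S_a$, an integer $L$, a set $\Lambda\subset[-L,L]^2\cap\Z^2$, and a height function $g$ such that $|g(x)-s\cdot x|\le\log L$ for all $x$.
\end{assumption}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that, under Assumption \ref{ass} and for $L\ge L_0(a)$, the Glauber dynamics on $\Omega_{\Lambda,g}$ satisfies
\[
T_{mix}\le L^2(\log L)^C .
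\]
If $\Lambda$ contains a square of side $\delta L$ and $L\ge L_0(a,\delta)$, then $T_{mix}\ge c(a,\delta)L^2$ with $c(a,\delta)>0$.
\end{theorem}

The equilibrium input is the following statement.

\begin{theorem}\label{th:var}
For every $a\in(0,1)$ there is $C_a<\infty$ such that, for all even $n$, all $s\in\mathbb S_a$ with $ns\in(2\Z)^2$ and all $z\in\Z^2$,
\[
\Var_{\mu_{n,s}}\big(h(z)\big)\le C_a\log(2+|z|).
\]
\end{theorem}

The bound is uniform in $n$, so it passes to every infinite-volume limit of the measures $\mu_{n,s}$.

\section{Preliminaries and strategy of the proof}\label{sec:prel}

We use standard facts on reversible chains \cite{LP}. The distance to equilibrium at time $t$ is at most $2^{-\lfloor t/T_{mix}\rfloor}$. The relaxation time satisfies $T_{rel}\le CT_{mix}$ and $T_{mix}\le T_{rel}\log(4|\Omega|)$. If at most $N$ sites can move, counting the entrances of the stationary Glauber dynamics into a set $A$ gives
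\begin{equation}\label{eq:ubt}
\P_{\pi_\Omega}(\exists\, t\le T:\ h_t\in A)\le(1+NT)\,\pi_\Omega(A).
\end{equation}

Using the same clocks and coins for all initial conditions preserves the pointwise order. As usual, it follows that $\pi_\Omega$ satisfies the FKG inequality and is stochastically increasing in $h^-$ and $h^+$. Likewise, $\pi_{\Lambda,g}$ is increasing on $\Lambda$ in the values of $g$ on $\partial\Lambda$. We also need the censoring inequality \cite[Th.~1.1]{PW}: if the dynamics starts from $h^+$, then suppressing updates according to a schedule chosen in advance makes its law stochastically larger. The symmetric statement holds for $h^-$.

It is convenient to see a surface as a stack. A \emph{cube} is a pair $(x,j)\in\Z^2\times\Z$ with $j\not\equiv x_1+x_2\pmod2$; we say that it lies in column $x$. Cubes are ordered by
\[
(x,j)\le(y,k)\iff |x-y|_1\le k-j .
\]
Thus $(y,k)$ covers $(x,j)$ exactly when $y\sim x$ and $k=j+1$. We write $\dn u$ and $\up u$ for the sets of cubes $\le u$ and $\ge u$. We identify $h$ with the down-closed set $\{(x,j):j<h(x)\}$, so that a flip adds or removes one cube. Given $h$, we put $x^\pm=(x,h(x)\pm1)$. In a periodic system cubes are taken modulo the periods. The condition $an>2$ ensures that the quotient is a partial order with the same covering relations.

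A cube is \emph{free} if it belongs to $h^+\setminus h^-$. We let $M$ be the number of free cubes, $b$ the largest size of a chain of free cubes, and $V(h)$ the number of free cubes in $h$. The next lemma, proved in Section \ref{sec:tower}, plays the role of the constrained mixing bound \cite[Th.~4.3]{CMT}.

\begin{lemma}\label{lem:mix}
There is an absolute constant $C$ such that, if $M\ge2$:
\begin{enumerate}
\item[(i)] in any system, periodic or not, the Glauber dynamics has $T_{rel}\le CM^6$ and $T_{mix}\le CM^7$;
\item[(ii)] in a non-periodic system it has $T_{mix}\le Cb^{26}M(\log M)^2$.
\end{enumerate}
\end{lemma}

Suppose that all free cubes are within vertical distance $H$ of a plane with slope in $\mathbb S_a$. If $(x,j)\le(y,k)$ are free, then $k-j\le 2H+(1-a)(k-j)$. Therefore
\begin{equation}\label{eq:b}
b\le 1+2H/a .
\end{equation}

Theorem \ref{th:var} will be used in the following form.

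\begin{corollary}\label{cor:fluct}
Let $L\ge L_0(a)$ and $H=(\log L)^2$. Let $B\subset[-3L,3L]^2$, let $Q$ be a plane with slope in $\mathbb S_a$, and let $\xi$ be a height function with $|\xi-Q|\le H$. Then
\[
\pi_{B,\xi}\big(\max|h-Q|>2H\big)\le L^{-20}.
\]
\end{corollary}

\begin{proof}
We first recall why $p(j)=\mu_{n,s}(h(z)=j)$ is log-concave; this is the cluster swap of \cite{Sheffield}. Take $h,h'$ with $h(z)=j-2$ and $h'(z)=j+2$. Let $U$ be the component of $z$ in the subset $\{h'-h\ge4\}$ of the torus. Then $0\notin U$, and $h'-h=2$ on $\partial U$. Replacing $(h,h')$ by $(h'-2,h+2)$ on $U$ gives two height functions equal to $j$ at $z$. The map is injective, because $U$ is the component of $z$ in $\{h'\le h\}$ for the new pair. Hence $p(j-2)p(j+2)\le p(j)^2$. The support of $p$ has no gaps, so $p$ has exponential tails on the scale of its standard deviation. By Theorem \ref{th:var}, for $t\ge0$,
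\begin{equation}\label{eq:tails}
\mu_{n,s}\big(|h(z)-s\cdot z|\ge t\big)\le C\exp\big(-ct/\sqrt{\log(2+|z|)}\big),
\end{equation}
with $C,c>0$ depending on $a$.

Now translate $B$ into $[2,7L]^2$ and let $n=10L$. Choose $s\in\mathbb S_a$ with $ns\in(2\Z)^2$ and within $2/n$ of the slope of $Q$ in each coordinate. By \eqref{eq:tails}, $|h(x)-s\cdot x|\le H/3$ on $B\cup\partial B$ with $\mu_{n,s}$-probability at least $1-L^{-30}$. Conditioning on the heights outside $B$, we find a boundary condition $\xi'$ such that this event has $\pi_{B,\xi'}$-probability at least $1-L^{-30}$. On $\partial B$ we have $\xi\le\xi'+k$ for an even integer $k\le Q(0)+4H/3+5$. Monotonicity then gives $h\le Q+2H$ with $\pi_{B,\xi}$-probability at least $1-L^{-30}$. The lower bound is symmetric.
\end{proof}

\subsection{Sketch of the proof of Theorem \ref{th:main}}

Let $H$ be polylogarithmic in $L$. Suppose that the surface stays below a parabolic cap of height $\lambda$ above the boundary plane. At distance $r\approx L\sqrt{H/\lambda}$ from a given point, the cap lies a multiple of $H$ below its tangent plane. By Lemma \ref{lem:mix} and Corollary \ref{cor:fluct}, after a time of order $r^2$ (up to logarithms) the height at that point has dropped by a multiple of $H$. So $\lambda$ is halved in about $\lambda/H$ steps, which take a total time of order $L^2$. When $\lambda$ is of order $H$, one more application of Lemma \ref{lem:mix} concludes.

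For Theorem \ref{th:var}, let $\cL$ be the generator of the tower dynamics, and solve $-\cL F=h(z)-\E h(z)$. The variance of $h(z)$ equals $\E(\cL F)^2$. It is also an average of the increments of $F$ under the addition of cubes near $z$. The Bochner inequality shows that $\E(\cL F)^2$ controls the spatial Dirichlet energy of these increments. In two dimensions, the square of the value of a function at a point is bounded by its energy times a logarithm, and this closes the estimate. The hard constraint creates one difficulty: the energy gives no information across regions where the surface is frozen. We show that such regions are small.

\section{Mixing time bounds}\label{sec:UB}

Put $H=(\log L)^2$, $A=5/\sqrt a$, $P(x)=s\cdot x$ and
\[
\psi(x)=1-\frac{|x|^2}{(AL)^2},
\]
where $|\cdot|$ is the Euclidean norm. Then $1/2\le\psi\le1$ for $|x|\le3L$. With an absolute constant $C_0$ fixed in Section \ref{sec:core}, define $t_0=0$ and
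\begin{equation}\label{eq:seq}
\lambda_i=6L-4Hi,\qquad r_i=AL\sqrt{6H/\lambda_i},\qquad t_{i+1}=t_i+r_i^2(\log L)^{C_0}.
\end{equation}
Let $i_{max}$ be the first $i$ with $\lambda_i<6A^2H$. For $i<i_{max}$ we have $r_i\le L$. Moreover,
\begin{equation}\label{eq:tmax}
t_{i_{max}}=6A^2L^2(\log L)^{C_0}\sum_{i<i_{max}}\frac H{\lambda_i}\le C_aL^2(\log L)^{C_0+1}.
\end{equation}
Consider the events
\[
\mathcal A_i=\big\{h_t\le P+\lambda_i\psi\ \text{ on $\Lambda$, for all }t\in[t_i,L^3]\big\}.
\]
Every $h\in\Omega_{\Lambda,g}$ satisfies $|h-P|\le 3L$, so $\mathcal A_0$ always holds. Here is the inductive statement.

\begin{theorem}\label{th:core}
If $L\ge L_0(a)$, then $\P(\mathcal A_i\setminus\mathcal A_{i+1})\le L^{-10}$ for every initial condition and every $i<i_{max}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main} (upper bound) given Theorem \ref{th:core}]
Let
\[
\Omega_*=\{h\in\Omega_{\Lambda,g}:|h-P|\le6A^2H\}.
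\]
Apply Theorem \ref{th:core} to $h$ and to $-h$, and sum over $i$. With probability at least $1-L^{-8}$, the chain stays in $\Omega_*$ during $[t_{i_{max}},L^3]$. On this event it coincides there with the Glauber dynamics of the system $\Omega_*$ started from $h_{t_{i_{max}}}$.

By \eqref{eq:b}, this system has $b\le C_aH$ and $M\le C_aL^2H$. By Lemma \ref{lem:mix}(ii), its dynamics is within $1/8$ of $\pi_{\Omega_*}$ after a time $L^2(\log L)^C$. By Corollary \ref{cor:fluct}, $\pi_{\Omega_*}$ is within $L^{-20}$ of $\pi_{\Lambda,g}$. Together with \eqref{eq:tmax}, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} (lower bound)]
We use the method of Davies \cite{Davies}. The maximal configuration is
\[
h^+(x)=\min_{y\notin\Lambda}\big(g(y)+|x-y|_1\big)\ge P(x)-\log L+a\,\mathrm{dist}(x,\Lambda^c),
\]
and a symmetric bound holds for $h^-$. Hence $M\ge c_1L^3$, with $c_1=c_1(a,\delta)>0$.

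Let $\cL_{G}$ be the generator of the Glauber dynamics and let $|\theta|\le1$. A flip changes $V$ by one, so for every function $f$,
\[
\langle f,e^{\theta V}\cL_{G}e^{-\theta V}f\rangle\le\tfrac12(\cosh\theta-1)|\Lambda|\,\|f\|^2\le\theta^2|\Lambda|\,\|f\|^2 .
\]
Consequently the transition probabilities satisfy, for $0\le\theta\le1$,
\[
p_t(h,h')\le\exp\big(-\theta|V(h)-V(h')|+\theta^2|\Lambda|t\big).
\]
There are at most $2^{|\Lambda|}$ states, and $|\Lambda|\le9L^2$. Take $\theta=20/(c_1L)$ and $t=c_1^2L^2/3600$. From any initial condition, $|V(h_t)-V(h_0)|\ge M/2$ then has probability at most $e^{-2L^2}$. The chains started from $h^+$ and $h^-$ therefore have almost disjoint laws at time $t$, and $T_{mix}\ge t$.
\end{proof}

\section{Proof of Theorem \ref{th:core}}\label{sec:core}

Fix $i<i_{max}$ and $z\in\Lambda$. Let $B=\{x\in\Z^2:|x-z|\le r_i\}$. Let $Q$ be the tangent plane to $P+\lambda_i\psi$ at $z$, lowered by $6H$. By \eqref{eq:seq},
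\begin{equation}\label{eq:cap}
P(x)+\lambda_i\psi(x)=Q(x)+6H\Big(1-\frac{|x-z|^2}{r_i^2}\Big).
\end{equation}
The partial derivatives of $\lambda_i\psi$ at $z$ are at most $12/A^2\le a/2$ in absolute value, so $Q$ has slope in $\mathbb S_{a/2}$. Define the system
\[
\tilde\Omega=\{h\in\Omega_{B,\lfloor Q\rfloor}:|h-Q|\le6H\}.
\]
Let $(\tilde h_t)_{t\ge t_i}$ be its Glauber dynamics, started at time $t_i$ from its maximal element and driven by the same clocks and coins as $h_t$. As in \cite{LT}, the disk $B$ need not be contained in $\Lambda$.

\begin{proposition}\label{prop:dom}
On the event $\mathcal A_i$, we have $h_t\le\tilde h_t$ on $B$ for all $t\in[t_i,L^3]$.
\end{proposition}

\begin{proof}
On $B\cup\partial B$ we have $\lambda_i\psi\ge\lambda_i/2\ge75H$. Since $g\le P+H$, on $\mathcal A_i$ the bound $h_t\le P+\lambda_i\psi$ holds on all of $B\cup\partial B$. By \eqref{eq:cap}, this gives
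\begin{equation}\label{eq:dom}
h_t\le Q+6H\ \text{ on }B,\qquad h_t\le\lfloor Q\rfloor\ \text{ on }\partial B .
\end{equation}
It also follows from \eqref{eq:cap} that $Q-6H\ge P+\lambda_i\psi-12H>g$ on $B$.

By \eqref{eq:dom}, the function equal to $\max(h_{t_i},\lfloor Q\rfloor)$ on $B$ and to $\lfloor Q\rfloor$ elsewhere belongs to $\tilde\Omega$. So the claim holds at time $t_i$. It could only fail at an update of a site $x\in B$ where the two heights agree. Such a site is in $\Lambda$, because $\tilde h_t>g$ on $B$. If $\tilde h$ moves down at $x$, then so does $h$. If $h$ moves up at $x$, then the neighbors of $x$ allow $\tilde h$ to do the same, and the new value respects the ceiling $Q+6H$ by \eqref{eq:dom}.
\end{proof}

The system $\tilde\Omega$ has $b\le C_aH$ and $M\le Cr_i^2H$. By Lemma \ref{lem:mix}(ii), we can fix $C_0$ so that $t_{i+1}-t_i$ exceeds $(\log L)^2$ times its mixing time. Then $\tilde h_{t_{i+1}}$ is within $L^{-20}$ of equilibrium. Corollary \ref{cor:fluct}, applied with $a/2$, gives
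\[
\pi_{\tilde\Omega}\big(h(z)>Q(z)+2H\big)\le2L^{-20}.
\]
By \eqref{eq:ubt}, outside an event of probability $L^{-13}$ we have, for all $t\in[t_{i+1},L^3]$,
\[
\tilde h_t(z)\le Q(z)+2H=P(z)+\lambda_i\psi(z)-4H\le P(z)+\lambda_{i+1}\psi(z).
\]
Proposition \ref{prop:dom} and a union bound over $z\in\Lambda$ complete the proof. \qed

\section{The tower dynamics}\label{sec:tower}

In this section $\Omega$ is any system, periodic or not. A \emph{tower} is a chain of cubes of the form $\{(x+ie,j+i):0\le i<k\}$, where $e\in\{\pm e_1,\pm e_2\}$ and $k\ge1$. The \emph{tower dynamics} of \cite{LRS} adds a tower disjoint from $h$, or removes a tower contained in $h$, whenever the result lies in $\Omega$. A tower $\alpha$ with $k$ cubes is added or removed at rate $\rho(\alpha)=\rho_k$, where
\[
\rho_1=2,\qquad\rho_k=1/k\quad(k\ge2).
\]
These rates decrease with $k$, and
\begin{equation}\label{eq:rates}
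(\rho_k+\rho_l)\rho_{k+l}\le\rho_k\rho_l .
\end{equation}
The dynamics is reversible for $\pi_\Omega$. We call $\cL$ its generator and $\cE$ its Dirichlet form.

We say that a cube or tower is \emph{addable} to $h$ if it can be added in this way, and we write the result as $h+\alpha$. An addable tower with top cube $u$ equals $\dn u\setminus h$. If $\alpha$ is addable to $h$ and $h\le h'\in\Omega$, then $\alpha\cap h'$ is an initial segment of $\alpha$. So $\alpha\setminus h'$ is either empty or a tower addable to $h'$.

\subsection{The drift of the volume}

Let $\Delta h(y)=\sum_{x\sim y}(h(x)-h(y))\in\{0,\pm2,\pm4\}$. Suppose that $u=x^+$ is addable to $h$. To each $y\sim x$ associate the cube $y^+$ if $\Delta h(y)\ge0$, and the cube $y^-$ otherwise. Let $\kappa(h,u)\in\{0,\dots,4\}$ be the number of these four cubes that are \emph{not} free. The following is the estimate of \cite{LRS}, with the boundary term made explicit.

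\begin{lemma}\label{lem:drift}
If the cube $u$ is addable to $h$, then $\cL V(h)-\cL V(h+u)=\kappa(h,u)$. In particular $\cL V$ is a non-increasing function on $\Omega$.
\end{lemma}

\begin{proof}
The four cubes covered by a given cube are incomparable, so a tower contains at most one of them. Hence the top of an addable tower is a free cube $y^+$ with $\Delta h(y)>0$.

Conversely, let $y^+$ be free. If $\Delta h(y)=4$, then $y^+$ is addable by itself. If $\Delta h(y)=2$, let $y+e$ be the only lower neighbor of $y$. The two neighbors of $y+e$ in the directions orthogonal to $e$ are adjacent to sites of height $h(y)+1$, so they are higher than $y+e$. Thus the only possible lower neighbor of $y+e$ is $y+2e$. Iterating, $\dn y^+\setminus h$ is a tower with at least two cubes. In both cases, the rate of the move times its size is $\Delta h(y)/2$. Removals are symmetric, so
\[
\cL V(h)=\frac12\sum_y\Big[(\Delta h(y))_+\mathbf 1_{\{y^+\text{ free}\}}-(\Delta h(y))_-\mathbf 1_{\{y^-\text{ free}\}}\Big].
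\]
When $u=x^+$ is added, the contribution of $x$ goes from $2$ to $-2$. For $y\sim x$, the value $\Delta h(y)$ grows by $2$. The contribution of $y$ then grows by $1$ if its associated cube is free, and is unchanged otherwise.
\end{proof}

\subsection{Proof of Lemma \ref{lem:mix}}

We couple two tower dynamics $h\le h'$ as follows. If $\alpha$ is addable to $h$ and $\alpha\setminus h'\ne\emptyset$, then at rate $\rho(\alpha)$ we add $\alpha$ to $h$ and $\alpha\setminus h'$ to $h'$ simultaneously. This is possible because $\rho(\alpha\setminus h')\ge\rho(\alpha)$, and because distinct addable towers have distinct tops. Removals from $h'$ are matched with removals from $h$ in the same way. All remaining rates are used for moves of one copy alone. The order is preserved, so the tower dynamics is monotone.

We now use a supermartingale argument in the manner of \cite{LRS,LT15}. By Lemma \ref{lem:drift}, $D=V(h')-V(h)$ has non-positive drift. Each free cube has at most $Cb^3$ free cubes above it, so $h'\setminus h$ has at least $D/(Cb^3)$ minimal elements. Each of them is added to $h$ alone at rate $2$.

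Let $\varphi(d)=d(1+\log(M/d))$, which is concave and non-decreasing on $[0,M]$. For $d\ge1$ it satisfies $\varphi(d-1)\le\varphi(d)-\varphi'(d)-1/(2d)$. Hence $\varphi(D)$ has drift at most $-1/(Cb^3)$ as long as $D>0$. Since $\varphi\le M$,
\begin{equation}\label{eq:coal}
\text{the expected coalescence time of any ordered pair is at most }Cb^3M .
\end{equation}
In particular the tower dynamics has relaxation time at most $CM^4$.

\emph{Proof of (i).} Write the addition of a tower as a sequence of flips, from its bottom to its top. By Cauchy--Schwarz, $\rho(\alpha)(F(h+\alpha)-F(h))^2$ is at most twice the sum of the squared increments of $F$ along these flips. A given flip is used by at most $4b^2$ pairs $(h,\alpha)$. So $\cE$ is at most $Cb^2$ times the Dirichlet form of the Glauber dynamics. Since $b\le M$ and $|\Omega|\le2^M$, (i) follows.

\emph{Proof of (ii).} Consider the blocks $B_k=bk+[0,2b)^2$, $k\in\Z^2$, that contain the column of some free cube. There are at most $4M$ of them, and every tower of free cubes lies over one of them. Let $\Pi_k$ be the conditional expectation given the heights outside $B_k$. Let $\cL_{bl}=\sum_k(\Pi_k-1)$ be the generator of the block dynamics, and $\cE_{bl}$ its Dirichlet form. Let $\cL_k$ and $\cE_k$ be the parts of $\cL$ and $\cE$ that involve only towers over $B_k$.

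Given the heights outside $B_k$, the operator $\cL_k$ generates the tower dynamics of a system. With $\Theta=16b^2$, the above coupling shows that $1+\cL_k/\Theta$ preserves increasing functions. For increasing $f_1,f_2$, the FKG inequality applied in the block to $f_1$ and $(1+\cL_k/\Theta)f_2$ gives $\cE_k(f_1,f_2)\le\Theta\langle f_1,(1-\Pi_k)f_2\rangle$. All terms in the sum defining $\cE(f_1,f_2)$ are non-negative, so
\[
\cE(f_1,f_2)\le\Theta\,\cE_{bl}(f_1,f_2).
\]
Both semigroups preserve increasing functions. It follows, as in \cite{FK}, that
\[
\tau\mapsto\langle e^{\tau\Theta\cL_{bl}}f_1,\ e^{(t-\tau)\cL}f_2\rangle
\]
is non-increasing on $[0,t]$. Take $f_2=V$, and $f_1=\mathbf 1_{\{h^+\}}$ or $f_1=-\mathbf 1_{\{h^-\}}$. Thus the difference between the expected volumes from $h^+$ and from $h^-$ is no larger for the block dynamics at time $t'=\Theta t$ than for the tower dynamics at time $t$. By \eqref{eq:coal}, it is at most $1/8$ for $t=Cb^3M\log M$.

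It remains to imitate the block dynamics by flips. Say that two blocks interact if they overlap or are adjacent; each block interacts with at most $25$ blocks. Sample the Poisson schedule of block updates on $[0,t']$. The depth of an update is the maximal length of a time-ordered sequence of updates that ends with it and in which consecutive blocks interact. The expected number of such sequences of length $d$ is at most $4M(25t')^d/d!$. Hence all depths are at most $100t'$, except with probability $4Me^{-t'}$.

Updates of equal depth do not interact, so the schedule can be performed in $100t'$ rounds of simultaneous updates. In each round, we run the Glauber dynamics in the corresponding blocks only, for a time $Cb^{21}\log M$. A block carries at most $4b^3$ free cubes. By (i), and for $C$ large, this reproduces the whole block dynamics up to an error $1/(32M)$ in total variation.

By the censoring inequality, at time $Cb^{26}M(\log M)^2$ the expected volumes of the Glauber dynamics from $h^+$ and from $h^-$ differ by at most $1/4$. Under the monotone coupling, all initial conditions have then coalesced with probability at least $3/4$. \qed

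\subsection{A Bochner-type inequality}

For $F:\Omega\to\R$ and a cube $u$ addable to $h$, let $G(h,u)=F(h+u)-F(h)$.

\begin{proposition}\label{prop:bochner}
For every $F:\Omega\to\R$,
\begin{multline}\label{eq:bochner}
\sum_h(\cL F(h))^2\ \ge\ \sum_{h,u,v}\big(G(h+v,u)-G(h,u)\big)^2\\
+\sum_{h,u,v}\big(G(h+u,v)-G(h,u)\big)^2+\sum_{h,u}\kappa(h,u)\,G(h,u)^2 .
\end{multline}
In each sum on the right, $u$ is addable to $h$. In the first, $v\ne u$ is also addable to $h$. In the second, $v$ covers $u$ and is addable to $h+u$.
\end{proposition}

\begin{proof}
Consider the directed graph on $\Omega$ with an edge $p=(h,h+\alpha)$ for each addable tower, and put $\rho_p=\rho(\alpha)$. For a function $\omega$ on edges, let
\[
\operatorname{div}\omega(h)=\sum_{p\text{ leaving }h}\rho_p\omega_p-\sum_{p\text{ entering }h}\rho_p\omega_p .
\]
If $dF$ denotes the increments of $F$ along the edges, then $\cL F=\operatorname{div}dF$.

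Each unordered pair of distinct towers $\alpha,\alpha'$ addable to $h$ determines two directed paths from $h$ to $h\cup\alpha\cup\alpha'$. One adds $\alpha$ and then $\alpha'\setminus\alpha$; the other adds $\alpha'$ and then $\alpha\setminus\alpha'$. Empty steps are omitted. We call this pair of paths an \emph{up-cell}. Its weight is $\rho(\alpha)\rho(\alpha')$ if the towers intersect, and half of this if they are disjoint. \emph{Down-cells} are defined symmetrically from pairs of removable towers. For disjoint towers, the same square is both an up-cell and a down-cell, so its total weight is again $\rho(\alpha)\rho(\alpha')$.

The curl of $\omega$ on a cell is the difference of its sums along the two paths. Define a symmetric matrix $K$ by
\[
\sum_{p,q}K_{pq}\,\omega_p\omega_q=\sum_h(\operatorname{div}\omega(h))^2+\sum_{\text{cells}}\text{weight}\times(\operatorname{curl}\omega)^2 .
\]
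For $\omega=dF$ the curls vanish, and this is the left side of \eqref{eq:bochner}.

\emph{We claim that $K_{pq}\le0$ for $p\ne q$.} The divergence term contributes $+\rho_p\rho_q$ if the two edges have the same starting point or the same endpoint, and $-\rho_p\rho_q$ if they are consecutive. A cell contributes its weight if $p,q$ form one of its paths, and minus its weight if they lie on different paths. When $p,q$ have the same starting point or endpoint, the positive term is cancelled by the cell that they generate. So only consecutive edges
\[
h\to h+\alpha\to h+\alpha+\beta
\]
need attention. We must show that the cells having this as a path have total weight at most $\rho(\alpha)\rho(\beta)$.

Let $\alpha_0$ be the set of cubes of $\alpha$ that lie below some cube of $\beta$. Let $\beta_0$ be the set of cubes of $\beta$ that lie above some cube of $\alpha$. An up-cell with this path must be generated by $\alpha$ and $\alpha_0\cup\beta$. A down-cell with this path must be generated by $\beta$ and $\alpha\cup\beta_0$. So there is at most one of each kind, and there are three cases.
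\begin{itemize}
\item If $\alpha_0=\emptyset$, then $\beta_0=\emptyset$. Both cells exist, each with weight $\rho(\alpha)\rho(\beta)/2$.
\item If $\alpha_0\neq\emptyset$ and at most one cell exists, the total weight is at most $\rho(\alpha)\rho(\beta)$, because $\rho_k$ decreases.
\item If $\alpha_0\ne\emptyset$ and both cells exist, then $\alpha_0\cup\beta$ and $\alpha\cup\beta_0$ are chains. This forces $\beta_0=\beta$ and $\alpha_0=\alpha$. The total weight is $(\rho(\alpha)+\rho(\beta))\rho(\alpha\cup\beta)$, and \eqref{eq:rates} applies.
\end{itemize}
This proves the claim. It also gives $K_{pq}\le-4$ for the pairs of edges in the first sum of \eqref{eq:bochner}. For the pairs in the second sum, $K_{pq}=-4+2=-2$.

Finally, let $\omega^0=dV>0$ and $\gamma_p=dF_p/\omega^0_p$. By the symmetry of $K$,
\begin{equation}\label{eq:gs}
\sum_{p,q}K_{pq}\,dF_p\,dF_q=\sum_p\omega^0_p(K\omega^0)_p\,\gamma_p^2+\sum_{\{p,q\}}(-K_{pq})\,\omega^0_p\omega^0_q\,(\gamma_p-\gamma_q)^2 .
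\end{equation}
Since $\omega^0$ has no curl, for $p=(h,h+\alpha)$ we have
\[
(K\omega^0)_p=\rho(\alpha)\big(\cL V(h)-\cL V(h+\alpha)\big).
\]
By Lemma \ref{lem:drift} this is non-negative, and it equals $2\kappa(h,u)$ when $\alpha=\{u\}$. So all terms on the right of \eqref{eq:gs} are non-negative. Keeping only those that involve single cubes gives \eqref{eq:bochner}.
\end{proof}

\section{Proof of Theorem \ref{th:var}}\label{sec:var}

Write $\mu=\mu_{n,s}$. In this section $C,c>0$ depend only on $a$. The function $h(z)-s\cdot z$ is periodic and bounded by $Cn$. We may therefore assume that $n$ is large and that $|z|_\infty\le n/2$.

\subsection{Frozen regions are small}

A \emph{run} of length $w$ is a horizontal or vertical segment of $w$ edges on which $h$ is monotone. A site is \emph{frozen} if $h$ is affine on the $3\times3$ square centered at it. Two sites are \emph{$*$-adjacent} if they are at $\ell^\infty$ distance one, and a \emph{frozen cluster} is a $*$-connected component of frozen sites. The squares of $*$-adjacent sites share a plaquette, so the affine function is the same throughout a cluster. From now on distances are in the $\ell^\infty$ norm.

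\begin{lemma}\label{lem:frozen}
\begin{enumerate}
\item[(i)] A given segment of length $w<n$ is a run with $\mu$-probability at most $2e^{-a^2w/2}$.
\item[(ii)] For $t\le\sqrt n$, the origin belongs to a frozen cluster of diameter at least $t$ with $\mu$-probability at most $Ce^{-t^c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We argue as in \cite{CEP}. Let the segment start at the origin, and reveal the heights along it one at a time. At each step there are at most two possible values, and they differ by $2$. By monotonicity, the two conditional expectations of the final height differ by at most $2$. The mean of the final height is at most $(1-a)w$ in absolute value, so the Azuma--Hoeffding inequality gives the bound.

(ii) The idea is that a long frozen cluster separates two neighboring level lines, and that these lines fluctuate enough to touch.

By reflecting the axes, we may assume that $h(x)=x_1+x_2$ on the cluster. The function $f(x)=(x_1+x_2-h(x))/2$ is integer-valued, and $f(x+e_i)-f(x)\in\{0,1\}$. In column $i$, meaning here the line $x_1=i$, the \emph{terrace} $\{f=0\}$ is the interval $[\ell^-(i),\ell^+(i))$, where
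\[
\ell^-(i)=\min\{y:f(i,y)\ge0\},\qquad\ell^+(i)=\min\{y:f(i,y)\ge1\}.
\]
Both functions are non-increasing. Call a column \emph{open} if it contains the center of a $3\times3$ square included in the terrace.

Let $t$ be large. With a small absolute constant $\epsilon$, put
\[
w=\lfloor t^\epsilon\rfloor,\qquad m=5w^3,\qquad N=\lfloor t/(10wm)\rfloor .
\]
By (i), we may assume that no run of length $w$ meets $[-2t,2t]^2$. Everything below takes place in a square of side less than $n$. We condition on the heights outside this square, so periodicity plays no role.

Within $[-2t,2t]^2$, the absence of long runs has three consequences:
\begin{itemize}
\item $\ell^+-\ell^-\le w$;
\item $\ell^\pm$ drop by at most $w$ from one column to the next;
\item $\ell^\pm$ take each value at most $w$ times.
\end{itemize}
A frozen cluster of diameter at least $t$ through the origin thus visits at least $t/(2w)$ consecutive columns within distance $\lceil t/2\rceil$ of the origin. Using the symmetry $h\mapsto-h(-\,\cdot)$, we may assume that it visits the columns $0,\dots,2mN$ there. These columns are then open, and $|\ell^\pm|\le t$ on them.

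Cut $[0,2mN]$ into $N$ windows $[k,k+2m]$. For a given window, set
\[
d^\pm=\ell^\pm(k)-\ell^\pm(k+2m),\qquad\bar\ell^\pm=\tfrac12\big(\ell^\pm(k)+\ell^\pm(k+2m)\big).
\]
Call the window \emph{upper} if $|\ell^+|\le t$ at its endpoints, $8w^2\le d^+\le2mw$, and $\ell^-(k+m)\ge\bar\ell^+-w$. Call it \emph{lower} if $|\ell^-|\le t$ at its endpoints, $8w^2\le d^-\le2mw$, and $\ell^+(k+m)\le\bar\ell^-+w$.

On our event the bounds on $d^\pm$ hold. The window is upper if $\ell^-(k+m)\ge\bar\ell^-$, and lower otherwise. So at least $N/2$ windows are of the same type. We bound the probability that $N/2$ windows are upper and all their columns are open. The other case is identical, with $\ell^-$ resampled instead of $\ell^+$.

Condition on the sets $\{f\ge j\}$ for $j\ne1$, and on $\ell^+$ everywhere except in the interior of the upper windows. This information determines which windows are upper. In different upper windows, $\ell^+$ is now independent. In each of them it is uniform among the non-increasing sequences with the given endpoints that lie below a ceiling, determined by $\{f\ge2\}$, and above the floor
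\[
\phi(i)=\max\big(\ell^-(i)+1,\ \ell^-(i-1)\big).
\]
If $\ell^+(i)=\phi(i)$, then either the terrace has only one site in column $i$, or it occupies disjoint rows in columns $i-1$ and $i$. In both cases column $i$ is not open.

Fix an upper window and write $d=d^+$. Let $\zeta$ be a uniform non-increasing sequence with the given endpoints and no other constraint. Its midpoint $\zeta(k+m)$ has a beta-binomial law on an interval of length $d$. This law is symmetric about $\bar\ell^+$, with variance
\[
\frac{d(d+2m)}{4(2m+1)}\ge\frac d4\ge2w^2 .
\]
Hence $\zeta(k+m)\le\bar\ell^+-w<\phi(k+m)$ with probability at least $1/(4d)$.

Let $\varpi$ be the law of $\zeta$ conditioned to stay below the ceiling, and let $E=\{\zeta\ge\phi\}$. By FKG, $\varpi(E^c)\ge1/(4d)$. The sequences below the ceiling form a system with at most $2md$ free cubes, through the encoding $x\mapsto x_1+x_2-2\cdot\mathbf 1_{\{x_2\ge\zeta(x_1)\}}$. A flip can leave $E$ only if $\zeta$ touches the floor in the interior of the window. The Poincar\'e inequality of Lemma \ref{lem:mix}(i), applied to $\mathbf 1_E$, gives
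\[
\varpi(E)\,\varpi(E^c)\le C(md)^6\,m\ \varpi\big(E\cap\{\zeta\text{ touches the floor}\}\big).
\]
The conditional law of $\ell^+$ is $\varpi(\cdot\,|E)$. Therefore, with conditional probability at least $m^{-C_1}$, the window contains a column that is not open; here $C_1$ is an absolute constant. The probability to be bounded is at most $\exp(-Nm^{-C_1}/2)$, which is less than $e^{-\sqrt t}$ if $\epsilon$ is small.
\end{proof}

\subsection{The network of thin cubes}

Let $Z=\{0,e_2,-e_2\}$. We work in the periodic system
\[
\Omega=\{h\in\mathcal H_{n,s}:h(0)=0,\ h(e_2)=h(-e_2)=1\},
\]
in which the origin is never frozen. Let $\nu$ be its uniform measure.

By Lemma \ref{lem:frozen}(i), a vertical segment of a suitable bounded length contains a vertical local minimum of $h$ with probability at least $1/2$. Translation invariance gives $\mu(\Omega)\ge c$, that is, $\nu\le C\mu$. By monotonicity, the law of $h(z)$ under $\mu$ lies stochastically between the laws of $h(z)-2$ and $h(z)$ under $\nu$. The two standard deviations thus differ by at most $2$, and it suffices to bound
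\[
\sigma^2=\Var_\nu(h(z)).
\]

Let $R(x)$ be the smallest integer $t\ge2$ such that no run of length $t$, and no frozen cluster of diameter at least $t$, comes within distance $2t$ of $x$. Let $\cG$ be the event that $R(x)\le\sqrt n$ for all $x$. By Lemma \ref{lem:frozen},
\begin{equation}\label{eq:R}
\nu(\cG^c)\le Ce^{-n^c},\qquad\nu\big(\mathbf 1_\cG R(x)^{20}\big)\le C\quad\text{for all }x .
\end{equation}
For $h\in\cG$, each construction below involves a region of diameter $O(\sqrt n)$. It can be read in the plane or on the torus indifferently.

\begin{definition}
For $h\in\cG$ and a cube $u=(x,j)$, let $D(u)=(\dn u\setminus h)\cup(\up u\cap h)$. The cube $u$ is \emph{thin} if $D(u)$ is contained in the union of the eight rays $\{(x+ie,j\pm i):i\ge0\}$, $e\in\{\pm e_1,\pm e_2\}$. We let $\mathcal T$ be the graph whose vertices are the thin cubes, two of them being joined if one covers the other.
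\end{definition}

Thus $D(u)$ is the set of cubes that must be moved in order to move $u$. A thin cube in column $x$ is $x^+$ or $x^-$, and the parts of the rays contained in $D(u)$ lie over runs. Apart from $u$ itself, cubes on different descending rays are incomparable, and the same holds for ascending rays. Hence all cubes of $D(u)$ are thin when $u$ is thin.

\begin{lemma}\label{lem:graph}
Let $h\in\cG$. One can assign to each site $x$ of the torus a thin cube $u_x$, lying in column $x$ if $x$ is not frozen, with the following property. If $y\sim x$, then $u_x$ and $u_y$ are joined by a path of $\mathcal T$ within distance $2R(x)$ of $x$. Moreover, two thin cubes in the same column have a common neighbor in $\mathcal T$.
\end{lemma}

\begin{proof}
If $x^+$ is not thin, then some descending path from $x$ makes a turn. So one of the four diagonal neighbors of $x$ has height $h(x)-2$. Likewise, if $x^-$ is not thin, a diagonal neighbor has height $h(x)+2$. If both happen, these two sites are opposite to each other, and $x$ is frozen. So each non-frozen site $x$ carries a thin cube $u_x$.

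Let $u\le v$ be thin. Every cube between them belongs to $D(u)$ or to $D(v)$, so it is thin. The cubes of two adjacent columns form a single chain. Hence thin cubes in adjacent columns are joined in $\mathcal T$ within these columns, and thin cubes in the same column have a common neighbor.

Let $\mathcal C$ be a frozen cluster. It meets each row in an interval. Indeed, in the notation of the previous proof, if $p$ is to the left of $q$ in $\mathcal C$, then the monotone function $f$ takes the same value at $p-(1,1)$ and $q+(1,1)$. So every site outside $\mathcal C$ is connected to infinity in the complement of $\mathcal C$. For a finite $*$-connected set, the sites that are $*$-adjacent to it and connected to infinity in its complement form a nearest-neighbor connected set (Kesten's lemma, see \cite{Timar}). Thus the sites outside $\mathcal C$ and $*$-adjacent to it form a connected set of non-frozen sites. Pick one of them, $x'$, and put $u_x=u_{x'}$ for all $x\in\mathcal C$. The required paths follow this boundary.
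\end{proof}

Fix $F:\Omega\to\R$. For $h\in\cG$ and a thin cube $u$, let
\[
h_u=(h\cup\dn u)\setminus\up u .
\]
If $u$ is free, then $h_u\in\Omega$ and $u$ is addable to $h_u$; we put $\gamma(u)=G(h_u,u)$. If $u$ is not free, we put $\gamma(u)=0$. For an edge $\{u,v\}$ of $\mathcal T$, let $k_{uv}=|D(u)\cup D(v)|$. Define the energy
\[
W(h)=\sum_{\{u,v\}\in\mathcal T}k_{uv}^{-11}\,\big(\gamma(u)-\gamma(v)\big)^2 .
\]

\begin{lemma}\label{lem:energy}
$\nu(\mathbf 1_\cG W)\le C\,\nu\big((\cL F)^2\big)$.
\end{lemma}

\begin{proof}
Let $u=(x,j)$ and $v=(y,j+1)$ form an edge of $\mathcal T$, and write $k=k_{uv}$. We claim that $\gamma(u)-\gamma(v)$ is a signed sum of at most $k+1$ terms whose squares appear on the right of \eqref{eq:bochner} with coefficient at least one. In each of them, the second argument of $G$ is $u$ or $v$, and the configuration differs from $h$ only within $D(u)\cup D(v)$. There is nothing to prove if neither cube is free.

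Suppose that $u$ is free, and let
\[
J=\big(h\cup(\dn v\cap h^+)\big)\setminus\up u\ \in\Omega .
\]
Then $h_u\le J$ and $J\setminus h_u\subset D(v)$. We pass from $h_u$ to $J$ by adding cubes one at a time, and $u$ remains addable throughout. So $\gamma(u)-G(J,u)$ is a sum of terms from the first sum of \eqref{eq:bochner}.

If $v$ is free too, then $v$ is addable to $J+u$, and $G(J,u)-G(J+u,v)$ is a term from the second sum. Moreover $J+u\le h_v$ and $h_v\setminus(J+u)\subset D(u)$. We pass from $J+u$ to $h_v$ as before, with $v$ addable throughout.

If $v$ is not free, it suffices to check that $\kappa(J,u)\ge1$. This is clear if $y\in Z$, so assume $y\notin Z$. We have $v\notin h^+$, $J(x)=j-1$ and $J(y)=j$. A neighbor $y'\ne x$ of $y$ has $J(y')=j+1$ unless $(y',j)\notin h^+$. In that case $(y',j)$ lies above an absent cube in a column of $Z$. This cube belongs to $D(v)$, so it lies on the descending ray from $v$ through $(y',j)$. Since $Z$ is a segment that does not contain $y$, it meets at most one of the four axis-parallel half-lines from $y$. Hence at least two neighbors of $y$ are higher than $y$ in $J$, so $\Delta J(y)\ge0$. The cube associated to $y$ is then $v$, which is not free. Thus $\kappa(J,u)\ge1$.

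The case where only $v$ is free is symmetric, and the claim is proved.

We now count how often a given term of \eqref{eq:bochner} is used, for a fixed value of $k$. The term determines one of the cubes $u,v$, so there are at most $8$ choices for the edge. The configuration in the term agrees with $h$ except on the first $k$ cubes of the four descending rays from $v$ and of the four ascending rays from $u$. A down-closed set meets each of these eight chains in an initial segment. So there are at most $(k+1)^8$ choices for $h$.

By Cauchy--Schwarz and Proposition \ref{prop:bochner},
\[
\sum_{h\in\cG}\ \sum_{\{u,v\}:\,k_{uv}=k}\big(\gamma(u)-\gamma(v)\big)^2\le Ck^9\sum_{h\in\Omega}(\cL F(h))^2 .
\]
Multiply by $k^{-11}$ and sum over $k$.
\end{proof}

\subsection{Conclusion of the proof}

We may assume $z\ne0$. Let $F$ solve $-\cL F=h(z)-\nu(h(z))$. Then $\nu((\cL F)^2)=\sigma^2$, and
\begin{equation}\label{eq:sigma}
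\sigma^2=\cE(F,h(z))=2\,\nu(X),\qquad X=\sum_\alpha\rho(\alpha)\big(F(h+\alpha)-F(h)\big).
\end{equation}
The sum runs over the towers that are addable to $h$ and have a cube in column $z$. There are at most $4n$ of them.

The system has at most $Cn^3$ free cubes. So \eqref{eq:coal} gives $\cE(F,F)\le Cn^{12}\sigma^2$. By Cauchy--Schwarz and \eqref{eq:R},
\begin{equation}\label{eq:bad}
\nu(\mathbf 1_{\cG^c}|X|)\le\cE(F,F)^{1/2}\big(8n\,\nu(\cG^c)\big)^{1/2}\le C\sigma .
\end{equation}

Now let $h\in\cG$. Let $S(x)$ be the sum of $|\gamma(u)-\gamma(v)|$ over the edges of $\mathcal T$ within distance $2R(x)$ of $x$. All these edges have $k_{uv}\le CR(x)$. By Lemma \ref{lem:graph},
\[
|\gamma(u_x)-\gamma(u_y)|\le S(x)\quad\text{for }y\sim x .
\]
Also $\gamma(u_0)=0$, since column $0$ contains no free cube.

The effective resistance between $z$ and $0$ on the torus is at most $C\log(2+|z|)$. Choose a deterministic unit flow from $z$ to $0$ with this energy. Let $\theta(x)$ be the sum of its absolute values on the edges at $x$. Then $\theta(z)\ge1$, and
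\[
\sum_x\theta(x)^2\le C\log(2+|z|),\qquad|\gamma(u_z)|\le\sum_x\theta(x)S(x).
\]

At most $4R(z)$ towers $\alpha$ appear in $X$. The cubes of such a tower are thin and free, and
\[
F(h+\alpha)-F(h)=\sum_{u\in\alpha}\gamma(u).
\]
Each $u\in\alpha$ is joined to $u_z$ within distance $2R(z)$ of $z$, so $|\gamma(u)|\le|\gamma(u_z)|+S(z)$. Since $\rho(\alpha)|\alpha|\le2$, we obtain
\[
|X|\le CR(z)\sum_x\theta(x)S(x).
\]

Each column meets a bounded number of edges of $\mathcal T$. Exchanging the order of summation and applying Cauchy--Schwarz,
\[
\Big(\sum_x\theta(x)S(x)\Big)^2\le CW\sum_y\Big(\sum_x\theta(x)R(x)^6\,\mathbf 1_{\{|x-y|_\infty\le2R(x)\}}\Big)^2 .
\]
The indicator is at most $CR(x)^3(1+|x-y|_\infty)^{-3}$, and this kernel is summable in two dimensions. By Young's inequality, the right side is at most $CW\sum_x\theta(x)^2R(x)^{18}$.

Lemma \ref{lem:energy}, H\"older's inequality and \eqref{eq:R} now give
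\[
\nu(\mathbf 1_\cG|X|)\le C\,\nu(\mathbf 1_\cG W)^{1/2}\Big(\sum_x\theta(x)^2\,\nu\big(\mathbf 1_\cG R(z)^2R(x)^{18}\big)\Big)^{1/2}\le C\sigma\sqrt{\log(2+|z|)} .
\]
Together with \eqref{eq:sigma} and \eqref{eq:bad}, this yields $\sigma^2\le C\sigma\sqrt{\log(2+|z|)}$, which proves Theorem \ref{th:var}. \qed

\end{document}
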